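\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cleq}{\preccurlyeq}
\newcommand{\Ot}{\widetilde{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sc}{Sc}
\newcommand{\mybox}[1]{\medskip\noindent\fbox{\parbox{6.3in}{#1}}\medskip}

\begin{document}
\title{Almost-Linear-Time Preconditioners for Graded Trusses\\ in 2 and 3 Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct preconditioners for simply connected trusses in two and three dimensions whose bars have very different lengths. Suppose that the truss is stiffly connected, that its $n$ triangles or tetrahedra have bounded aspect ratio, and that its bars have comparable weights, or weights scaled to their lengths as in finite element elasticity. Then we solve linear equations in its stiffness matrix to accuracy $\epsilon$ in time $n^{1+o(1)}\log(1/\epsilon)$. The longest bar may be $2^{n^{o(1)}}$ times as long as the shortest, and the body may have arbitrarily thin parts, hinges and cavities. The best earlier bound for such trusses comes from nested dissection, and is $n^{3/2+o(1)}$ in three dimensions.
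\end{abstract}

\section{Preconditioning}

An iterative solver for a positive definite matrix $A$ is fast if we can cheaply apply an operator close to $A^{-1}$. We will build such an operator from a chain of matrices, each stiffer than the last, and each a graph Laplacian except on a shrinking set of variables.

We identify a symmetric matrix $A$ with the form $A(x)=x^TAx$, and write $A\cleq B$ when $B-A$ is positive semidefinite.

\begin{theorem}[see \cite{Axe}]\label{iter}
Let $A$ be positive definite and let $Z$ be symmetric, with $aA^{-1}\cleq Z\cleq bA^{-1}$ for known $a,b>0$. Preconditioned conjugate gradient solves a system in $A$ with $\|\tilde x-x\|_A\le\epsilon\|x\|_A$ using $O(\sqrt{b/a}\log(1/\epsilon))$ multiplications by $A$ and $Z$. Using $O(\sqrt{b/a})$ such multiplications, Chebyshev iteration applies a symmetric linear operator $Z'$ with $\frac12A^{-1}\cleq Z'\cleq 2A^{-1}$.
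\end{theorem}

For singular $A$ we apply this on the range of $A$.

\subsection{Eliminating Variables}

\begin{definition}
The {\bf Schur complement} of a positive semidefinite form $M$ onto a set $C$ of its variables is
$\Sc(M,C)(x)=\min\{M(z): z|_C=x\}$.
\end{definition}

Schur complements preserve the order $\cleq$, and may be taken in stages. If $M$ is positive definite and $F$ is the complement of $C$, then block elimination gives
\begin{equation}\label{block}
M^{-1}=\begin{bmatrix}M_{FF}^{-1}&0\\0&0\end{bmatrix}+X\,\Sc(M,C)^{-1}X^T,
\qquad X=\begin{bmatrix}-M_{FF}^{-1}M_{FC}\\ I\end{bmatrix}.
\end{equation}
Substituting an approximation of $\Sc(M,C)^{-1}$ gives an equally good approximation of $M^{-1}$.

\subsection{Laplacians}

\begin{theorem}\label{lap}
Let $M$ be the Laplacian of a connected weighted graph with $N$ edges. The following hold with probability $1-\delta$, with bounds stated up to powers of $\log(N/\delta)$.
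\begin{enumerate}
\item \cite{ST} A symmetric operator between $(1-\epsilon)M^+$ and $(1+\epsilon)M^+$ can be built and applied in time $N\log(1/\epsilon)$. The same holds for principal submatrices of $M$.
\item \cite{SS,Tropp} The {\bf leverage} of every edge, which is its weight times its effective resistance, can be found within a factor of $2$ in time $N$. Keep each edge independently, either surely or with probability at least $c\log(N/\delta)$ times its leverage, and divide its weight by that probability. For a large enough constant $c$, the result is within a factor of $2$ of $M$.
\item \cite{DKPRS} For any vertex set $C$, a Laplacian with $|C|$ edges that is within a factor of $2$ of $\Sc(M,C)$ can be found in time $N$.
\end{enumerate}
\end{theorem}

\section{Trusses and Stiffness Matrices}

\begin{definition}
A {\bf $d$-dimensional truss} is a finite simplicial complex embedded in $\R^d$ whose maximal simplices, called {\bf cells}, all have dimension $d$. Vertex $i$ lies at $v_i$. Each edge $e=(i,j)$ is a {\bf bar}, with length $|e|=|v_i-v_j|$ and weight $\gamma(e)>0$. The {\bf stiffness matrix} $A$ is given, on displacements $y_i\in\R^d$, by
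\[
A(y)=\sum_{e=(i,j)}\frac{\gamma(e)}{|e|}\Big\langle y_i-y_j,\frac{v_i-v_j}{|e|}\Big\rangle^2 .
\]
\end{definition}

\begin{definition}
A connected truss is {\bf stiffly-connected} if, for every vertex, the cells containing it are connected through shared facets. It is {\bf simply connected} if the union of its cells is.
\end{definition}

Our main result is an algorithm {\tt GradedSolver} with the following guarantee. We count operations on real numbers.

\begin{theorem}[Main Result]\label{main}
Fix $d\in\{2,3\}$, $\alpha\in[-1,2]$ and positive constants $\theta,\gamma_{min},\gamma_{max}$. Consider any stiffly-connected, simply connected $d$-dimensional truss with $n$ cells such that
\begin{itemize}
\item every cell contains a ball of radius $\theta$ times its diameter,
\item every bar has $\gamma_{min}|e|^\alpha\le\gamma(e)\le\gamma_{max}|e|^\alpha$.
\end{itemize}
Let $\Delta$ be the ratio of the longest bar length to the shortest, and let $L=\log_2(n\Delta)$. With high probability, {\tt GradedSolver} solves a consistent system in $A$ to relative error $\epsilon$ in the $A$-norm in time
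\[
n\cdot 2^{O(\sqrt{\log n\log L})}\,L^{O(1)}\log(1/\epsilon).
\]
This is $n^{1+o(1)}\log(1/\epsilon)$ whenever $\log\Delta\le n^{o(1)}$.
\end{theorem}

The case $\alpha=0$ is that of comparable weights. The case $\alpha=d-1$ covers linear elasticity with piecewise linear elements, traction boundary conditions, and Lam\'e parameters bounded above and below by positive constants. Indeed, on each well-shaped cell the element matrix and the truss matrix have the same null space and the same scale, so they agree up to constants.

Daitch and Spielman \cite{DS} solve stiffly-connected planar trusses in time about $n^{5/4}$. Kyng, Peng, Schwieterman and Zhang \cite{KPSZ} solve 3-dimensional trusses made of $q$ convex pieces of bounded aspect ratio in time $q^{1/3}n^{5/3}$, or somewhat less with fast matrix multiplication. Both require $\Delta=O(1)$, which excludes adaptively refined meshes, and \cite{KPSZ} asks whether this restriction is necessary. Laplacian preconditioners such as those of \cite{BHV} allow refinement, but for elasticity they lose the Korn constant of the body, which is unbounded here.

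The best bound we know of for the trusses of Theorem~\ref{main} is that of nested dissection \cite{LRT,MT,AY}. With the recently announced matrix multiplication exponent $9/4$ \cite{OAI}, it is $n^{9/8+o(1)}$ for $d=2$ and $n^{3/2+o(1)}$ for $d=3$. Even exponent $2$ would leave $n^{4/3}$ for $d=3$. Some geometric hypothesis is to be expected, since general trusses are as hard as general linear systems \cite{KZ}. We do not treat bodies with handles, which \cite{DS,KPSZ} allow when $\Delta=O(1)$.

\subsection{Rigid-Body Extension}

We may assume that $L$ exceeds a large constant. We write $a\lesssim b$ for $a\le L^{O(1)}b$, and $a\approx b$ if also $b\lesssim a$. The notation $\Ot$ hides powers of $L$. Each randomized step is run with failure probability $2^{-cL}$ for a large constant $c$, and we assume that all of them succeed.

Rescale so that every cell has diameter at least a large fixed power of $L$. Let $x_f$ be the centroid of cell $f$, and let $h_f$ be its diameter rounded up to an integer.

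\begin{definition}
The {\bf cell graph} $G$ has the set $V$ of cells as its nodes, with an edge $fg$ of length $\ell_{fg}=h_f+h_g$ whenever $f$ and $g$ share a vertex. With $s=\alpha+1\in[0,3]$, put
\[
m_f=h_f^s,\qquad m_{fg}=\ell_{fg}^s,\qquad \vol(S)=\sum_{f\in S}h_f^3 .
\]
\end{definition}

Distances and diameters of sets of cells are measured in $G$, and $B(S,r)$ is the set of cells within distance $r$ of $S$. The next two lemmas are proved in Appendix~\ref{apx:truss}.

\begin{lemma}\label{graph}
\begin{enumerate}
\item $G$ has bounded degree, and $h_f=O(h_g)$ for every edge $fg$.
\item For $f\ne g$, both $|x_f-x_g|$ and $h_f+h_g$ are at most $\dist(f,g)$. If $r\ge h_f$ then $\vol(B(f,r))=O(r^3)$.
\item An edge set that meets every triangle of $G$ in an even number of edges is a cut.
\end{enumerate}
\end{lemma}

Part 3 is the only consequence of simple connectivity that we use.

As in \cite{ShT,DS}, we precondition with a larger matrix. Give each cell its own rigid motion $r_f(x)=u_f+\omega_f(x-x_f)$, where $u_f\in\R^d$ and $\omega_f$ is a skew-symmetric matrix. Orient the edges arbitrarily, and define $E(r)=S(u,\omega)+Q(\omega)$ by
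\[
S(u,\omega)=\sum_{fg}\frac{m_{fg}}{\ell_{fg}^2}\,|u_f-u_g-\omega_f(x_f-x_g)|^2,
\qquad
Q(\omega)=\sum_{fg}m_{fg}|\omega_f-\omega_g|^2 .
\]
For each vertex $i$ choose a cell $f(i)$ containing it. Put $(\Pi r)_i=r_{f(i)}(v_i)$ and $D_0(y)=\sum_i h_{f(i)}^{s-2}|y_i|^2$.

\begin{lemma}\label{ext}
$A(y)$ is within constant factors of $\min_r\big(E(r)+D_0(y-\Pi r)\big)$.
\end{lemma}

The $u$-block of $E$ is a Laplacian, so by \eqref{block} it remains to precondition
\[
\Phi(\omega)=Q(\omega)+\min_u S(u,\omega).
\]
For each $k$ we will stiffen $\Phi$, by a factor of about $k^2$, into a form $\Phi_k$ that is a Laplacian plus a term on about $n/k$ cells. Passing from $\Phi_k$ to $\Phi_{Kk}$ then costs about $K$ iterations and shrinks the hard term by a factor of $K$, so the two effects cancel.

The obstacle is that a graded mesh can form a very soft joint out of very few cells. In a simply connected body, minimal cuts are connected. So a soft joint is either a long hinge, which uses many cells, or a narrow neck, which lies on no loop. Section~\ref{sec:term} counts the hinges, and Sections~\ref{sec:zones} and~\ref{sec:glue} remove the necks.

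\section{Zones and Patches}\label{sec:zones}

We cover the cells by regions that have no necks and that overlap in the pattern of a tree. We start from the layering tree of the distance function (see \cite{CD}).

\begin{definition}
Fix a root cell $o$. The {\bf level} of $f$ is $\phi(f)=\dist(o,f)$. For an integer $t\ge0$, a {\bf branch} $\nu$ of level $t(\nu)=t$ is a connected component of $\{\phi\ge t\}$. The branches form a tree under inclusion, growing downward from the root branch $V$ at level $0$. The {\bf path} of $f$ consists of the branches containing it, one at each level $0,\dots,\phi(f)$.

The {\bf rim} of $\nu$ is the set of endpoints of edges leaving $\nu$, and the {\bf inner rim} is the part of the rim in $\nu$. For the root branch both are $\{o\}$.
\end{definition}

By \cite{Bou,LLR}, $O(L^2)$ shortest path computations give $O(L^2)$ functions on $V$ whose largest difference on any two cells $f,g$ lies between $\dist(f,g)/O(L)$ and $\dist(f,g)$. We use their ranges on the rim to give each non-root branch a {\bf width} $D(\nu)$, which lies between the diameter of its rim and $O(L)$ times that diameter. The root branch has width $h_o$.

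\begin{lemma}\label{branch}
The inner rim of every branch is connected. For some $\kappa=O(L)$, whenever $\nu'$ is below $\nu$,
\begin{equation}\label{growth}
D(\nu')\le\kappa\big(D(\nu)+t(\nu')-t(\nu)\big).
\end{equation}
\end{lemma}

Let $\beta=1/(8\kappa L)$. The {\bf rank} of a branch with $N$ cells is $\lfloor\log_2N\rfloor$. The {\bf stem} of $\nu$ consists of $\nu$ and its ancestors at levels at least $t(\nu)-\beta D(\nu)$. We call $\nu$ {\bf settled} if $t(\nu)\ge\beta D(\nu)$ and its whole stem has a single rank. Starting regions only at settled branches will keep their neighborhoods from piling up.

\begin{definition}
Certain branches are {\bf tops}. The root branch is a top. The {\bf children} of a top $\sigma$ are the highest settled branches $\tau$ below it such that
\[
t(\tau)\ge t(\sigma)+D(\sigma)\qquad\text{or}\qquad D(\tau)\le D(\sigma)/2,
\]
and these are also tops. A child is {\bf full} if the first condition holds, and {\bf narrow} otherwise. The {\bf zone} of $\sigma$ is the set of its cells that lie in none of its children.

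Let $Z_\sigma$ be the union of the zones of $\sigma$ and of the tops reached from it through narrow children only. Let $U_\sigma$ be the union of the zone of $\sigma$ and the sets $Z_\tau$ of all its children. We say $\sigma$ {\bf feeds} $\tau$ if $\tau$ is a child of $\sigma$, or is reached from a child through narrow children only.
\end{definition}

Note that $Z_\sigma\subseteq U_\sigma$, and that $U_\sigma\cap\tau=Z_\tau$ when $\sigma$ feeds $\tau$.

We call the sets $U_\sigma$ and $Z_\sigma$ the {\bf regions} of $\sigma$. Each region $Y$ has a {\bf margin} $R_Y$, and we write $\bar Y=B(Y,R_Y)$. The margin of $U_\sigma$ is $R_\sigma=\beta D(\sigma)/4$. The margin of $Z_\tau$ is the least $R_\sigma$ over $\sigma=\tau$ and all $\sigma$ that feed $\tau$. Thus $\bar Z_\tau\subseteq\bar U_\sigma$ for all these $\sigma$.

\begin{lemma}\label{region}
\begin{enumerate}
\item Every region is connected, and every edge has both ends in some $U_\sigma$.
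\item If $f\in U_\sigma$, and $\nu$ is on the path of $f$ with $t(\nu)\ge t(\sigma)$, then $\phi(f)-t(\nu)\lesssim D(\nu)$. Each region $Y$ of $\sigma$ has $\diam Y\lesssim D(\sigma)\approx R_Y$.
\item Each cell lies in $\Ot(1)$ of the sets $\bar Y$.
\item All regions can be computed in time $\Ot(n)$.
\end{enumerate}
\end{lemma}

Part 2 is the sense in which regions have no necks. Lemmas~\ref{branch} and~\ref{region} are proved in Appendix~\ref{apx:regions}. We subdivide the regions at every scale with the following tool, whose use for covers of small overlap appears in \cite{Fil}.

\begin{theorem}[\cite{MPVX}]\label{mpx}
Given $R>0$ and a graph with $N$ nodes and positive edge lengths, one shortest path computation produces a random partition into connected clusters. With probability $1-\delta$, all clusters have diameter $O(R\log(N/\delta))$. A given ball of radius $r$ meets $j$ or more clusters with probability at most $(1-e^{-2r/R})^{j-1}$.
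\end{theorem}

Apply this to $G$ for each power of two $R\ge1$ up to the largest margin. There are $O(L)$ such scales. At each of them, clusters have diameter $O(RL)$ and every ball of radius $2R$ meets $O(L)$ clusters.

\begin{definition}
A {\bf patch} of a region $Y$ is given by a {\bf core} $X$ and a {\bf scale} $R$, in one of two ways.
\begin{itemize}
\item The {\bf main patch} has $X=Y$ and $R=R_Y$.
\item A {\bf cluster patch} has a power of two $R\le R_Y/L^2$ as its scale, and has $X=B(\mathcal K,R)$ for a cluster $\mathcal K$ of that scale. We require $X$ to meet $Y$.
\end{itemize}
We write $P=X\cap Y$, $\bar P=B(X,R)$ and $R_P=R$, and we let $x_P$ be the centroid of a cell of $P$.
\end{definition}

The next lemma follows at once from these definitions and Lemma~\ref{region}. In its last part, take the cluster of $f$ at the least scale $R\ge r$ if that scale is allowed, and the main patch otherwise.

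\begin{lemma}\label{patch}
For every patch of $Y$, the sets $X$ and $\bar P$ are connected, $\bar P\subseteq\bar Y$, and $\diam\bar P\lesssim R_P$. Each cell lies in $\Ot(1)$ of the sets $\bar P$. For $f\in Y$ and $r\ge1$, some patch of $Y$ with $R_P\lesssim r$ contains $B(f,r)\cap Y$, and either is the main patch or has $\bar P\supseteq B(f,r)$.
\end{lemma}

\section{Terminal Lemma}\label{sec:term}

For a patch $P$ and a function $z$ on $\bar P$, let
\[
\|z\|_P^2=\sum_{f\in P}m_f|z_f|^2,\qquad Q_P(z)=\sum_{fg\subseteq\bar P}m_{fg}|z_f-z_g|^2,
\]
and let $\langle z\rangle_P$ be the mean of $z$ on $P$ with weights $m_f$. We show that, however the patch is graded, it is no softer than a path with the same number of cells. Local eigenvalue problems of this kind also underlie the coarse spaces of \cite{GenEO}.

\begin{lemma}[Terminal Lemma]\label{terminal}
For every patch $P$:
\begin{enumerate}
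\item $\|z-\langle z\rangle_P\|_P^2\lesssim|\bar P|^2Q_P(z)$ for all $z$.
\item Given $1\le k\le|\bar P|$, we can find in time $\Ot(|\bar P|)$ a set $C_P\subseteq P$ of $\Ot(|\bar P|/k)$ {\bf terminals} such that $\|z\|_P^2\le k^2Q_P(z)$ for all $z$ vanishing on $C_P$.
\end{enumerate}
\end{lemma}

It suffices to treat scalar functions. We begin with an isoperimetric inequality.

\begin{lemma}\label{iso}
Let $T\subseteq\bar P$, let $\Gamma$ be the set of edges between $T$ and $\bar P\setminus T$, and let $\delta$ be their total length. Then
\[
\min\{\vol(P\cap T),\vol(P\setminus T)\}\lesssim\delta^3 .
\]
\end{lemma}

\begin{proof}
Let $P$ be a patch of a region $Y$ of $\sigma$, with core $X$, and let $c$ be a large constant. If $\delta>R_P/c$, then $\bar P$ has at least two cells, and Lemma~\ref{graph} gives $\vol(P)\lesssim R_P^3\lesssim\delta^3$. So assume $\delta\le R_P/c$.

Link two edges of $\Gamma$ if they lie in a common triangle. Let $\Gamma_1,\Gamma_2,\dots$ be the linked classes that contain an edge inside $X$, and let $\delta_i$ be the total length of $\Gamma_i$. Fix an endpoint $z\in X$ of an edge of $\Gamma_i$. All endpoints of $\Gamma_i$ are within $\delta_i$ of $z$.

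A triangle containing an edge of $\Gamma_i$ is within $O(\delta_i)$ of $z$, so it lies in $\bar P$. It therefore has exactly two edges in $\Gamma$, and both are in $\Gamma_i$. By Lemma~\ref{graph}, $\Gamma_i$ is the boundary in $G$ of a set $T_i$ with $o\notin T_i$. As $X$ is connected, $1_T+\sum_i1_{T_i}$ is constant modulo $2$ on $X$. So one of $P\cap T$ and $P\setminus T$ lies in $\bigcup_iT_i$.

It is now enough to show that $\dist(f,z)\lesssim\delta_i$ for all $f\in T_i\cap Y$, since then $\vol(T_i\cap Y)\lesssim\delta_i^3$. A shortest path from any $g\in T_i$ to $o$ crosses $\Gamma_i$, so
\begin{equation}\label{behind}
\dist(g,z)\le\phi(g)-\phi(z)+2\delta_i .
\end{equation}
Let $t=\phi(z)+\delta_i+1$. By \eqref{behind}, we need only show that $\phi(f)-t\lesssim\delta_i$, and we may assume $\phi(f)\ge t$. Let $\nu$ be the branch of level $t$ containing $f$. No edge of $\Gamma_i$ touches $\nu$, so $\nu$ and its rim lie in $T_i$. The rim cells outside $\nu$ have level below $t$, so they are within $3\delta_i$ of $z$ by \eqref{behind}. Their neighbors are within $O(\delta_i)$ of $z$. Hence $D(\nu)\lesssim\delta_i$.

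If $t\ge t(\sigma)$, then Lemma~\ref{region}(2) finishes the proof. Otherwise $t(\sigma)-t\le R_\sigma$, because $z\in\bar Y$. Then \eqref{growth} gives $D(\sigma)\le\kappa D(\nu)+D(\sigma)/2$. So $D(\sigma)\lesssim\delta_i$, and $\phi(f)-t\le R_\sigma+\phi(f)-t(\sigma)\lesssim\delta_i$.
\end{proof}

The next step is where we need $s\le3$.

\begin{lemma}\label{fk}
Suppose $z\ge0$ is supported on $N$ cells of $\bar P$ that contain at most half of $\vol(P)$. Then $\|z\|_P^2\lesssim N^2Q_P(z)$.
\end{lemma}

\begin{proof}
For $\lambda>0$ let $T=\{z>\lambda\}$, and suppose that $T$ meets $P$. Define $\Gamma$ and $\delta$ as in Lemma~\ref{iso}, so that $1\le|\Gamma|=O(N)$. H\"older's inequality, Lemma~\ref{iso}, and H\"older's inequality again give
\[
\|1_T\|_P\le N^{\frac12-\frac s6}\vol(P\cap T)^{\frac s6}
\lesssim N^{\frac12-\frac s6}\,\delta^{\frac s2}
\lesssim N^{\frac12-\frac s6+\max(0,\frac s2-1)}\sum_{fg\in\Gamma}m_{fg}^{1/2}.
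\]
The last exponent of $N$ is at most $1/2$ for $0\le s\le3$. Integrating over $\lambda$,
\[
\|z\|_P\lesssim N^{1/2}\sum_{fg\subseteq\bar P}m_{fg}^{1/2}|z_f-z_g| .
\]
Only $O(N)$ terms are nonzero, so Cauchy-Schwarz completes the proof.
\end{proof}

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $\Sc(Q_P,P)$ relative to $\|\cdot\|_P^2$. To bound them we use the localization argument of Lee, Oveis Gharan and Trevisan \cite{LOT}. We repeat it because our masses are not the degrees.

\begin{lemma}\label{weyl}
For $80\le j\le|P|$ we have $\lambda_j\gtrsim(j/|\bar P|)^2$.
\end{lemma}

\begin{proof}
Extend the first $j$ orthonormal eigenvectors to $\bar P$ with least energy, and collect them in a map $F:\bar P\to\R^j$. Then $Q_P(F)\le j\lambda_j$. Give $f\in P$ the weight $m_f|F_f|^2$, and the other cells weight zero, so that the total weight is $j$.

On the cells with $F_f\ne0$, use the distance $\rho(f,g)$ between the unit vectors $F_f/|F_f|$ and $F_g/|F_g|$. For every unit vector $y$ we have $\sum_{f\in P}m_f\langle y,F_f\rangle^2=1$. So a set of $\rho$-diameter at most $1$ has weight at most $4$.

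By Theorem~\ref{mpx} there are $r=1/O(L)$ and a partition into sets of $\rho$-diameter at most $1$ in which the {\bf padded} cells have weight at least $j/2$. Here a cell is padded if its ball of radius $r$ lies in its own part. Merge parts into at least $j/20$ disjoint groups, each with padded weight between $1$ and $5$. If $I_i$ is the set of padded cells in group $i$, put
\[
z^i_f=|F_f|\max\{0,1-\rho(f,I_i)/r\},
\]
with $z^i_f=0$ where $F_f=0$. These functions have disjoint supports, and $\|z^i\|_P^2\ge1$. Since $|F_f|\rho(f,g)\le2|F_f-F_g|$, we have $|z^i_f-z^i_g|\le(1+2/r)|F_f-F_g|$. Each edge touches at most two supports, so $\sum_iQ_P(z^i)\lesssim j\lambda_j$.

Fewer than $j/40$ supports have more than $40|\bar P|/j$ cells, and at most one contains more than half of $\vol(P)$. At least $j/80$ functions remain, and Lemma~\ref{fk} gives $Q_P(z^i)\gtrsim(j/|\bar P|)^2$ for each of them.
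\end{proof}

\begin{proof}[Proof of Lemma~\ref{terminal}]
For part 1, subtract from $z$ its median on $P$ with respect to $\vol$, and apply Lemma~\ref{fk} to the positive and negative parts. Subtracting the mean instead gives a norm that is no larger.

For part 2, view $k^2Q_P+\|\cdot\|_P^2$ as a Laplacian in which each $f\in P$ is joined to a ground node by an edge of weight $m_f$. By Lemma~\ref{weyl}, the leverages of these ground edges sum to
\[
\sum_j\frac1{1+k^2\lambda_j}\lesssim|\bar P|/k .
\]
Sample the ground edges as in Theorem~\ref{lap}(2), keep all other edges, and let $C_P$ be the set of cells whose ground edge survives. Then $|C_P|\lesssim|\bar P|/k$ by a Chernoff bound. On functions vanishing on $C_P$ the sampled form equals $k^2Q_P$, and it is at least half of $k^2Q_P+\|\cdot\|_P^2$.
\end{proof}

\section{Gluing Lemma}\label{sec:glue}

We now define the stiffened forms. Each patch gets its own auxiliary field $a^P:\bar P\to\R^d$, from which it predicts the displacement
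\[
\pi^P(f)=a^P_f+\omega_f(x_f-x_P).
\]
For $k\ge1$, let
\[
T_{k,P}=\frac{\|u-\pi^P\|_P^2+k^2Q_P(a^P)}{R_P^2},
\qquad
\Phi_k(\omega)=k^2Q(\omega)+\min_{u,a}\Big(S(u,\omega)+\sum_PT_{k,P}\Big).
\]
Scaling up one part of a form so that the rest can be thinned out is an idea from \cite{KMP}.

\begin{lemma}\label{chain}
$\Phi_1\approx\Phi$, and $\Phi_k\cleq\Phi_{Kk}\cleq K^2\Phi_k$ for all $k,K\ge1$.
\end{lemma}

\begin{proof}
Only $\Phi_1\lesssim\Phi$ needs an argument. Given $u$, take $a^P_f=u_f-\omega_f(x_f-x_P)$. Then $\pi^P=u$ and
\[
a^P_f-a^P_g=\big(u_f-u_g-\omega_f(x_f-x_g)\big)-(\omega_f-\omega_g)(x_g-x_P).
\]
For an edge in $\bar P$, both $\ell_{fg}$ and $|x_g-x_P|$ are $\lesssim R_P$. So $T_{1,P}$ is at most $L^{O(1)}$ times the terms of $E$ inside $\bar P$. Now sum over $P$ using Lemma~\ref{patch}.
\end{proof}

Fix $k$. Call a patch {\bf heavy} if $|\bar P|>k$, and {\bf light} otherwise. The {\bf heavy form} involves only the fields of heavy patches:
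\[
H_k(a,\omega)=\sum_{P\text{ heavy}}\frac{k^2Q_P(a^P)}{R_P^2}
+\sum_{P,P'\text{ heavy}}\ \sum_{f\in P\cap P'}\frac{m_f|\pi^P(f)-\pi^{P'}(f)|^2}{\max(R_P,R_{P'})^2}.
\]

\begin{lemma}[Gluing Lemma]\label{glue}
$\Phi_k(\omega)\approx k^2Q(\omega)+\min_aH_k(a,\omega)$.
\end{lemma}

The triangle inequality through $u$ gives $H_k\lesssim\sum_PT_{k,P}$, which is one direction. For the other, fix $\omega$ and the heavy fields. We must build $u$ at a cost of $\lesssim k^2Q+H_k$.

Define the {\bf misfit} $\mu(f)$ of a cell to be the sum of
\begin{itemize}
\item $|\omega_f-\langle\omega\rangle_P|$, over light $P\ni f$;
\item $|a^{P'}_f-\langle a^{P'}\rangle_P|/R_{P'}$, over light $P\ni f$ and heavy $P'$ with $\bar P\subseteq\bar P'$;
\item $|\pi^P(f)-\pi^{P'}(f)|/\max(R_P,R_{P'})$, over heavy $P,P'\ni f$.
\end{itemize}
There are $\Ot(1)$ terms. Applying Lemma~\ref{terminal}(1) to the first two kinds, and using the overlap bound of Lemma~\ref{patch}, we get
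\begin{equation}\label{misfit}
\sum_fm_f\mu(f)^2\lesssim k^2Q(\omega)+H_k(a,\omega).
\end{equation}
Write $\mu(f,f')=\mu(f)+\mu(f')$. Note that $|\omega_f-\omega_{f'}|\le\mu(f,f')$ when $f,f'$ share a light patch. We use $\mu$ as a pointwise gradient in the manner of \cite{Haj}.

\begin{definition}
Let $\tilde\pi^P=\pi^P$ for heavy $P$, and let $\tilde\pi^P(f)=\langle\omega\rangle_P\,x_f$ for light $P$. A function $u$ {\bf fits} $P$ if
\[
\big|(u-\tilde\pi^P)(f)-(u-\tilde\pi^P)(f')\big|\lesssim R_P\,\mu(f,f')\qquad\text{for all }f,f'\in P.
\]
A function $w$ is {\bf smooth} on a set if $|w(f)-w(f')|\lesssim\dist(f,f')\,\mu(f,f')$ on that set.
\end{definition}

Adding a smooth function preserves fit. We say that a patch $P$, of any region, lies {\bf within} a top $\sigma$ if $P\subseteq U_\sigma$ and $\bar P\subseteq\bar U_\sigma$.

\begin{claim}\label{local}
For every top $\sigma$ there is a function $\psi^\sigma$ on $U_\sigma$ that fits every patch within $\sigma$.
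\end{claim}

\begin{proof}
Let $P_0$ be the main patch of $U_\sigma$. If it is light, then so is every patch $P$ within $\sigma$. Since $|\langle\omega\rangle_{P_0}-\langle\omega\rangle_P|\le\mu(f)$ for $f\in P$, we may take $\psi^\sigma=\tilde\pi^{P_0}$.

Now suppose that $P_0$ is heavy. Let $\varrho(f)$ be the least $r$ with $|B(f,r)|>k$. This function is $1$-Lipschitz and at least $h_f$. For $f\in P$ we have $R_P<\varrho(f)$ if $P$ is light, and $\varrho(f)\lesssim R_P$ if $P$ is heavy. In particular $\varrho(f)\approx\varrho(f')$ when $f,f'$ share a light patch.

For $f\in U_\sigma$ and $r\ge\varrho(f)$, Lemma~\ref{patch} gives a patch $P(f,r)$ of $U_\sigma$ with scale $\lesssim r$, and this patch is heavy. Let $q(f)$ be the prediction of $P(f,\varrho(f))$ at $f$. By the definition of $\mu$,
\begin{equation}\label{q1}
|q(f)-\pi^P(f)|\lesssim R_P\,\mu(f)\qquad\text{for every heavy }P\ni f.
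\end{equation}
If $f,f'$ lie in a light patch $P$ within $\sigma$, we also have
\begin{equation}\label{q2}
|q(f)-q(f')-\omega_f(x_f-x_{f'})|\lesssim\varrho(f)\,\mu(f,f').
\end{equation}
To see this, take $P'=P(f,\max\{\varrho(f),\diam\bar P\})$. Then $P\subseteq P'$, $\bar P\subseteq\bar P'$ and $R_{P'}\lesssim\varrho(f)$. By \eqref{q1} we may replace $q$ by $\pi^{P'}$. What remains is
\begin{equation}\label{preddiff}
\pi^{P'}(f)-\pi^{P'}(f')-\omega_f(x_f-x_{f'})=(a^{P'}_f-a^{P'}_{f'})+(\omega_f-\omega_{f'})(x_{f'}-x_{P'}),
\end{equation}
and both terms are $\lesssim R_{P'}\mu(f,f')$.

We average $q$ at a scale just below $\varrho$. Since $\varrho\lesssim R_\sigma$ on $U_\sigma$, we can fix $\Lambda=L^{O(1)}$ with $\Lambda\ge2L^2$ and $1\le\varrho/\Lambda\le R_\sigma/L^2$ there. Call a cluster patch $I$ of $U_\sigma$ {\bf active} if its cluster $\mathcal K_I$ contains a cell $f_0\in U_\sigma$ with $R_I\le\varrho(f_0)/\Lambda<2R_I$. Then $\bar I\subseteq B(f_0,\varrho(f_0)/2)$. So $I$ is light, and $\varrho\approx R_I$ on it.

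Every cell of $U_\sigma$ lies in the cluster of some active patch. So the functions $\max\{0,1-\dist(f,\mathcal K_I)/R_I\}$, over active $I$, sum to at least $1$ on $U_\sigma$. Normalize them to a partition of unity $\chi_I$, with $\chi_I$ supported on $I$. For $f,f'$ in a common light patch,
\begin{equation}\label{pou}
\sum_I|\chi_I(f)-\chi_I(f')|\lesssim\dist(f,f')/\varrho(f).
\end{equation}
Let $f_I$ minimize $\mu$ on $I$, and put
\[
\rho_I(x)=q(f_I)+\omega_{f_I}(x-x_{f_I}),\qquad \psi^\sigma(f)=\sum_I\chi_I(f)\,\rho_I(x_f).
\]
For $f\in I$, inequality \eqref{q2} and the choice of $f_I$ give
\begin{equation}\label{rhoI}
|\rho_I(x_f)-q(f)|\lesssim\varrho(f)\mu(f),\qquad|\omega_{f_I}-\omega_f|\le2\mu(f).
\end{equation}
Together with \eqref{q1}, this shows that $\psi^\sigma$ fits every heavy patch within $\sigma$.

Finally let $f,f'$ lie in a light patch $P$ within $\sigma$. Put $e_I(x)=\rho_I(x)-q(f)-\omega_f(x-x_f)$. If $I$ contains $f$ or $f'$, then by \eqref{q2} and \eqref{rhoI} the linear part of $e_I$ is $O(\mu(f,f'))$, and $|e_I(x_{f'})|\lesssim\varrho(f)\mu(f,f')$. Now
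\[
\psi^\sigma(f)-\psi^\sigma(f')-\omega_f(x_f-x_{f'})
=\sum_I\chi_I(f)\big(e_I(x_f)-e_I(x_{f'})\big)+\sum_I\big(\chi_I(f)-\chi_I(f')\big)e_I(x_{f'}).
\]
By \eqref{pou}, both sums are $\lesssim R_P\mu(f,f')$. As $|\omega_f-\langle\omega\rangle_P|\le\mu(f)$, it follows that $\psi^\sigma$ fits $P$.
\end{proof}

Next we join these functions. We are free to translate each of them, because the tops form a tree.

\begin{claim}\label{global}
There is a function $u$ on $V$ such that $u-\psi^\sigma$ is smooth on $U_\sigma$ for every top $\sigma$.
\end{claim}

\begin{proof}
If $\sigma$ feeds $\tau$, then $\psi^\tau-\psi^\sigma$ is smooth on $Z_\tau$. Indeed, distinct $f,f'\in Z_\tau$ share a patch of $Z_\tau$ of scale $\lesssim\dist(f,f')$. That patch lies within both $\sigma$ and $\tau$, so both functions fit it.

For a non-root top $\tau$ and $f\in\tau$, let $t_f$ be the level of the child of $\tau$ containing $f$, or $\phi(f)$ if there is none. Put
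\[
\eta_\tau(f)=\min\{1,(t_f-t(\tau))/D(\tau)\},
\]
and let $\eta_\tau=0$ outside $\tau$. For an edge $fg$ with $\phi(f)\le\phi(g)$, the path of $f$ is an initial part of the path of $g$. So $\eta_\tau$ is $1/D(\tau)$-Lipschitz. It is constant on each child of $\tau$, and equals $1$ on each full child.

Working downward, we define a constant $c_\tau$ for each top and an incoming function $\hat\psi^\tau$ on $Z_\tau$. The incoming function will be a convex combination, with constant coefficients, of the functions $\psi^\sigma+c_\sigma$ for $\sigma$ feeding $\tau$. For the root $\sigma$, set $c_\sigma=0$, and use $\psi^\sigma$ both as $u$ on its zone and as the incoming function of each child.

Given $\hat\psi^\tau$, choose $c_\tau$ so that
\[
w_\tau=\psi^\tau+c_\tau-\hat\psi^\tau
\]
vanishes at a cell minimizing $\mu$ on $Z_\tau$. Use the blend $\hat\psi^\tau+\eta_\tau w_\tau$ both as $u$ on the zone of $\tau$ and as the incoming function of each child $\tau'$. For a full child, the blend means $\psi^\tau+c_\tau$. For a narrow child it is defined because $Z_{\tau'}\subseteq Z_\tau$, and every top that feeds $\tau$ also feeds $\tau'$.

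Each $w_\tau$ is a constant plus a convex combination of the differences $\psi^\tau-\psi^\sigma$. So it is smooth on $Z_\tau$, with no loss accumulating down the tree. By the choice of $c_\tau$,
\begin{equation}\label{wsmall}
|w_\tau(f)|\lesssim D(\tau)\,\mu(f)\qquad\text{on }Z_\tau .
\end{equation}
Extend $w_\tau$ by zero outside $Z_\tau$. Unwinding the recursion, on $U_\sigma$ we have
\[
u-\psi^\sigma-c_\sigma=-(1-\eta_\sigma)w_\sigma+\sum_{\tau\text{ fed by }\sigma}\eta_\tau w_\tau ,
\]
where the first term is absent for the root.

Each term has the form $\zeta w_\tau$, where $\zeta$ takes values in $[0,1]$, is $1/D(\tau)$-Lipschitz, and vanishes on $U_\sigma\setminus Z_\tau$. Such a product is smooth on $U_\sigma$. For two cells of $Z_\tau$, use the smoothness of $w_\tau$ and \eqref{wsmall}. If only $f$ lies in $Z_\tau$, use $\zeta(f)\le\dist(f,f')/D(\tau)$ and \eqref{wsmall}. Only $\Ot(1)$ terms are nonzero at any cell, so the sum is smooth.
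\end{proof}

\begin{proof}[Proof of Lemma~\ref{glue}]
Every patch lies within the top of its own region, so the function $u$ of Claim~\ref{global} fits every patch. Let $c$ be the value of $u-\tilde\pi^P$ at a cell minimizing $\mu$ on $P$. Then $|u-\tilde\pi^P-c|\lesssim R_P\,\mu$ throughout $P$.

If $P$ is heavy, give it the field $a^P+c$. If $P$ is light, give it the constant field $c+\langle\omega\rangle_Px_P$, whose prediction differs from $\tilde\pi^P+c$ by $(\omega_f-\langle\omega\rangle_P)(x_f-x_P)$. Summing over patches,
\[
\sum_PT_{k,P}\lesssim\sum_fm_f\mu(f)^2+H_k(a,\omega).
\]

It remains to bound $S$. By Lemmas~\ref{region} and~\ref{patch}, each edge $fg$ lies in a patch $P$ with $R_P\lesssim\ell_{fg}$. If $P$ is light, the term of $fg$ in $S$ is $\lesssim m_{fg}\mu(f,g)^2$. If $P$ is heavy, then by \eqref{preddiff} it is
\[
\lesssim m_{fg}\big(\mu(f,g)^2+|a^P_f-a^P_g|^2/R_P^2+|\omega_f-\omega_g|^2\big).
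\]
Summing over edges and applying \eqref{misfit} completes the proof.
\end{proof}

\subsection{Sparsifying the Heavy Form}

Choose terminals $C_P$ for each heavy patch by Lemma~\ref{terminal}, and let $C_k$ be their union. Then $\sum_P|C_P|\lesssim\sum_P|\bar P|/k\lesssim n/k$.

\begin{lemma}\label{sparse}
In time $\Ot(n)$ we can find a positive semidefinite form $\tilde H_k(a,\omega)$ with $\Ot(n/k)$ nonzero entries such that
\begin{itemize}
\item it depends only on $\omega|_{C_k}$ and on the values $a^P|_{C_P}$,
\item its $a$-block is a Laplacian in each coordinate,
\item the form $W_k(\omega)=\min_a\tilde H_k(a,\omega)$ satisfies $\Phi_k\approx k^2Q+W_k$.
\end{itemize}
\end{lemma}

\begin{proof}
The {\bf home} of a heavy patch $P$ is the cube containing $x_P$ in the grid of side $R$, where $R$ is the power of two with $R\le R_P<2R$. Consider a home $\square$ with side $R$ and center $x_\square$. Its {\bf members} are the heavy patches of scale less than $2R$ that meet a heavy patch whose home is $\square$. Each member has $|x_P-x_\square|\lesssim R$, so each patch is a member of $\Ot(1)$ cubes.

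Build a graph $J_\square$ with a node $(P,f)$ for each member $P$ and each $f\in\bar P$. For each member, include a copy of the edges inside $\bar P$, with weights $k^2m_{fg}/R^2$. For members $P\ne P'$ and $f\in P\cap P'$, join $(P,f)$ to $(P',f)$ with weight $m_f/R^2$. These graphs have total size $\Ot(n)$.

Apply Theorem~\ref{lap}(3) to each component, to get a sparse approximation $\tilde J_\square$ of the Schur complement onto the nodes $(P,f)$ with $f\in C_P$. Define
\[
\tilde H_k=\sum_\square\tilde J_\square(y^\square),\qquad y^\square_{P,f}=a^P_f+\omega_f(x_\square-x_P).
\]
The first two properties and the size bound are clear. By Lemma~\ref{glue}, it remains to compare $\tilde H_k$ with $H_k$, up to multiples of $k^2Q$.

Given complete fields, we have $y^\square_{P,f}-y^\square_{P',f}=\pi^P(f)-\pi^{P'}(f)$, and
\[
Q_P(y^\square_{P,\cdot})/R^2\lesssim Q_P(a^P)/R_P^2+Q_P(\omega).
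\]
Hence $\tilde H_k\le2\sum_\square J_\square(y^\square)\lesssim H_k+k^2Q$.

Conversely, suppose we are given $\omega$ and the values of the fields on terminals. Let $\hat y^\square$ be the least-energy extension of the terminal values in $J_\square$, so that $\sum_\square J_\square(\hat y^\square)\le2\tilde H_k$. Extend each field using its home $\square$, by $a^P_f=\hat y^\square_{P,f}-\omega_f(x_\square-x_P)$. This gives
\begin{equation}\label{fields}
\sum_Pk^2Q_P(a^P)/R_P^2\lesssim\tilde H_k+k^2Q .
\end{equation}
Let $P,P'$ be heavy patches that meet, with $R_{P'}\le R_P$, and let $\square$ be the home of $P$, with side $R$. Both are members of $\square$. On $P\cap P'$,
\[
\pi^P(f)-\pi^{P'}(f)=(\hat y^\square_{P,f}-\hat y^\square_{P',f})+z_f,
\qquad z_f=\hat y^\square_{P',f}-a^{P'}_f-\omega_f(x_\square-x_{P'}).
\]
The first difference is paid for by an edge of $J_\square$. The function $z$ vanishes on $C_{P'}$, so Lemma~\ref{terminal}(2) gives
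\[
\frac{\|z\|_{P'}^2}{R^2}\le\frac{k^2Q_{P'}(z)}{R^2}
\lesssim\frac{k^2Q_{P'}(\hat y^\square_{P',\cdot})}{R^2}+\frac{k^2Q_{P'}(a^{P'})}{R_{P'}^2}+k^2Q_{P'}(\omega).
\]
For fixed $P'$ and $\square$, each $f$ is counted for $\Ot(1)$ patches $P$. Summing and using \eqref{fields}, we get $H_k\lesssim\tilde H_k+k^2Q$.
\end{proof}

\section{Solving the Linear System}

Figure~\ref{alg} gives the algorithm. It nests Chebyshev iterations as in \cite{AV,ST}, using a number of stages $J$ that we choose below. From now on we fix $u_o=0$ and $\omega_o=0$, which makes $E$ and all the forms $F_j$ and $F'_j$ positive definite. This does not change $\Phi$, since $S$ is invariant under translations.

\begin{figure}[ht]
\mybox{
$\mathtt{GradedSolver}$
\begin{enumerate}
\item Build the cell graph, the regions and the patches.
\item Set $K=\lceil n^{1/J}\rceil$. For $0\le j\le J$, apply Lemma~\ref{sparse} with $k=K^j$.
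\item Set $V_0=V$, and $V_j=\{o\}\cup\bigcup_{i\ge j}C_{K^i}$ for $j\ge1$. Find a sparse approximation $\tilde Q_j$ of $\Sc(Q,V_j)$ by Theorem~\ref{lap}(3). On the rotations in $V_j$, define
\[
F_j=K^{2j}\tilde Q_j+W_{K^j},\qquad F'_j=K^{2j+2}\tilde Q_j+W_{K^{j+1}}\quad(j<J).
\]
\item For $j=J-1,\dots,0$, define an operator $\mathcal Z_j$ by Chebyshev iteration on $F_j$. As preconditioner, use formula \eqref{block} for $F'_j$ with $C=V_{j+1}$, putting $\mathcal Z_{j+1}$ in place of the inverse of the Schur complement.
\item Define $\mathcal Z_E$ by formula \eqref{block} for $E$, eliminating $u$ and putting $\mathcal Z_0$ in place of $\Phi^{-1}$.
\item Run conjugate gradient on $A$ with the preconditioner $D_0^{-1}+\Pi\mathcal Z_E\Pi^T$.
\end{enumerate}
}
\caption{The {\tt GradedSolver} algorithm}\label{alg}
\end{figure}

We have $|V_j|\lesssim1+n/K^j$. No patch is heavy for $k=K^J\ge n$, so $V_J=\{o\}$ and $\mathcal Z_J$ acts on no variables. Steps 1--3 take time $\Ot(n)$.

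We claim that $\mathcal Z_j$ is within a constant factor of $F_j^{-1}$. The forms $W_{K^j}$ and $W_{K^{j+1}}$ depend only on $V_j$, so Lemma~\ref{sparse} gives
\[
F_j\approx\Sc(\Phi_{K^j},V_j),\qquad F'_j\approx\Sc(\Phi_{K^{j+1}},V_j).
\]
By Lemma~\ref{chain}, then,
\[
F_j\lesssim F'_j\lesssim K^2F_j .
\]
Since $W_{K^{j+1}}$ depends only on $V_{j+1}$, we also have
\[
\Sc(F'_j,V_{j+1})=K^{2j+2}\Sc(\tilde Q_j,V_{j+1})+W_{K^{j+1}},
\]
which is within a factor of $4$ of $F_{j+1}$. By induction, the preconditioner in step 4 is within a constant factor of $(F'_j)^{-1}$. So $\Ot(K)$ Chebyshev iterations prove the claim.

Each of these iterations makes one call to $\mathcal Z_{j+1}$ and solves a constant number of Laplacian systems of size $\Ot(1+n/K^j)$. Multiplying by $W_{K^j}$ needs a solve in the $a$-block of $\tilde H_{K^j}$. The blocks that \eqref{block} inverts or multiplies by come from $\tilde Q_j$ alone.

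We replace each of these solves, and those of step 5, by the symmetric operator of Theorem~\ref{lap}(1) with accuracy $2^{-cL}$. This changes $W_k$ by at most $2^{-cL}$ times the $\omega$-block of $\tilde H_k$. All our matrices have norm $2^{O(L)}$, and all eigenvalues of $E$, $F_j$ and $F'_j$ are at least $2^{-O(L)}$. So for a large constant $c$, the replacement changes each bound above by at most a factor of $2$. The Chebyshev iteration resets this factor at every stage.

The time $t_j$ to apply $\mathcal Z_j$ therefore satisfies
\[
t_j\le KL^{O(1)}\big(1+n/K^j+t_{j+1}\big).
\]
Since $K^J\le2^Jn$, this gives $t_0\le nKL^{O(J)}$.

Now $F_0\approx\Phi_1\approx\Phi$, so $\mathcal Z_E\approx E^{-1}$. Let $b$ be in the range of $A$, so that it is orthogonal to all rigid motions. By Lemma~\ref{ext},
\begin{align*}
b^TA^+b=\max_y\big(2b^Ty-A(y)\big)
&\approx\max_{y,r}\big(2b^Ty-D_0(y-\Pi r)-E(r)\big)\\
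&=b^T\big(D_0^{-1}+\Pi E^{-1}\Pi^T\big)b .
\end{align*}
In the last step we may take $r_o=0$, because subtracting one rigid motion from $y$ and from every $r_f$ changes nothing. So step 6 needs $\Ot(\log(1/\epsilon))$ iterations, and the total time is
\[
n^{1+1/J}L^{O(J)}\log(1/\epsilon).
\]
Taking $J=\lceil\sqrt{\log n/\log L}\,\rceil$ proves Theorem~\ref{main}.

\appendix

\section{Truss Lemmas}\label{apx:truss}

\begin{proof}[Proof of Lemma~\ref{graph}]
Every cell occupies a solid angle bounded below at each of its vertices, so each vertex lies in $O(1)$ cells. Cells that share a facet have comparable diameters. Since the truss is stiffly-connected, cells that share a vertex are joined by a chain of $O(1)$ shared facets. This proves part 1.

The first statement of part 2 follows by summing along a path. If $r\ge h_f$, the cells of $B(f,r)$ have diameter at most $r$, have disjoint interiors, and lie within Euclidean distance $2r$ of $x_f$. So $\sum h_g^d=O(r^d)$ over these cells, and hence $\sum h_g^3=O(r^3)$.

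For part 3, every nonempty intersection of cells is a simplex. So the nerve of the cells is homotopy equivalent to their union, and is simply connected. Its edges are those of $G$, and its 2-faces are triangles of $G$. Thus every cycle of $G$ is a sum of triangles modulo $2$. The given edge set then meets every cycle evenly, so it is a cut.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ext}]
In this proof $\asymp$ means equality up to constant factors. Let $e_f(y)$ be the sum of the squared elongations of the bars of $f$, so that $A(y)\asymp\sum_fh_f^{s-2}e_f(y)$. For a rigid motion $r$ with linear part $\omega$, let $|r|_f^2=|r(x_f)|^2+h_f^2|\omega|^2$. The term of the edge $fg$ in $E$ is $\asymp h_f^{s-2}|r_f-r_g|_f^2$.

A simplex is infinitesimally rigid, and a rigid motion that vanishes on a facet is zero. The shapes of our cells range over a compact set. Therefore
\[
e_f(y)\asymp\min_r\sum_{i\in f}|y_i-r(v_i)|^2,
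\qquad
|r|_f^2\asymp\sum_{i\in\varphi}|r(v_i)|^2\quad\text{for each facet $\varphi$ of $f$}.
\]
Given $y$, let $r_f$ attain the first minimum. If $f$ and $g$ share a facet, then $|r_f-r_g|_f^2=O(e_f+e_g)$. If they share only a smaller face, add this bound along a chain of $O(1)$ shared facets. Hence $E(r)+D_0(y-\Pi r)=O(A(y))$.

Conversely, for any $r$ and any vertex $i$ of $f$,
\[
|y_i-r_f(v_i)|\le|y_i-(\Pi r)_i|+O(|r_{f(i)}-r_f|_f).
\]
Summing the squares with weights $h_f^{s-2}$ gives $A(y)=O(E(r)+D_0(y-\Pi r))$.
\end{proof}

\section{Region Lemmas}\label{apx:regions}

We use repeatedly that a shortest path from $f\in\nu$ toward $o$ reaches the inner rim of $\nu$ within distance $\phi(f)-t(\nu)$, without leaving $\nu$.

\begin{proof}[Proof of Lemma~\ref{branch}]
The first statement is a standard argument (see \cite{Tim}). A non-root branch and its complement are both connected, so the edges leaving it form a minimal cut. Link two of these edges if they lie in a common triangle. By Lemma~\ref{graph}(3) each linked class is itself a cut, so there is only one class. The inner endpoints of linked edges are equal or adjacent, so the inner rim is connected.

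For \eqref{growth}, let $t=t(\nu')-t(\nu)$, and take an edge $fg$ with $g\in\nu'$ and $f\notin\nu'$. Then $\phi(f)<t(\nu')$. If $f\notin\nu$, both ends are on the rim of $\nu$. Otherwise $f$ is within $t$ of that rim. Then $h_f\le D(\nu)+t$, and so $\ell_{fg}=O(D(\nu)+t)$. Thus the rim of $\nu'$ has diameter $O(D(\nu)+t)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{region}]
{\em Part 1.} Let $fg$ be an edge with $\phi(f)\le\phi(g)$. This edge leaves every branch on the path of $g$ whose level exceeds $\phi(f)$. Such a branch has width at least $\ell_{fg}\ge\phi(g)-\phi(f)$. If it is a top $\tau$, it therefore has no full child on this path. The same holds for all later tops on the path, so $g\in Z_\tau$.

It follows that if $f$ is in the zone of $\sigma$, then $f,g\in U_\sigma$. It also follows that each $Z_\tau$ contains the inner rim of $\tau$. If $g$ lies in a region of $\tau$ and $f\in\tau$, then $f$ lies in that region too, since its path is an initial part of the path of $g$. So each cell of a region is joined inside the region to the inner rim, which is connected.

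{\em Part 2.} Consider a downward path that continues for $\delta$ levels below a branch of width $\delta$. The widths at these levels are at most $2\kappa\delta$. The rank is monotone and takes at most $L$ values, so it is constant on some $\delta/L$ consecutive levels. The last of these branches is settled, as $2\kappa\delta\beta=\delta/(4L)$. In particular, on any downward path a top $\tau$ is followed within $(2\kappa+1)D(\tau)$ levels by a child or by the end of the path.

Now let $\delta=D(\nu)$, and let $\tau$ be the last top on the path of $f$ at a level at most $t(\nu)$. If $D(\tau)<4\kappa\delta$, then the next top or the end of the path comes within $\Ot(\delta)$ levels of $\nu$. Otherwise the settled branch found above has width at most $D(\tau)/2$, and the same conclusion holds. By \eqref{growth}, the next top has width $\lesssim\delta$. It is strictly below $\sigma$ and $f\in U_\sigma$, so every later top on the path is a narrow child. Their widths decrease geometrically, and hence $\phi(f)-t(\nu)\lesssim\delta$.

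Taking $\nu=\sigma$ gives $\diam U_\sigma\lesssim D(\sigma)$. A child of $\sigma$ has width $\lesssim D(\sigma)$ by \eqref{growth}, and so does every top that $\sigma$ feeds. This gives the statement about margins.

{\em Part 3.} It suffices to count the non-root tops $\sigma$ with $f\in\bar U_\sigma$ and $D\le D(\sigma)<2D$, for each of $O(L)$ powers of two $D$. For such a top, $|\phi(f)-t(\sigma)|\lesssim D$. A walk of length at most $R_\sigma$ joins $U_\sigma$ to $f$, and it stays at levels at least $t(\sigma)-R_\sigma$. So the upper three quarters of the stem of $\sigma$ lie on the path of $f$. They include a branch whose level is a multiple of $\lfloor\beta D/2\rfloor$. There are $\Ot(1)$ possibilities for this branch.

We claim that no branch lies on the stems of two such tops. Both tops would have the same rank as that branch, so they could not be disjoint. One would thus lie below the other, at most $2\beta D$ levels away. Every branch between them has width greater than $2\beta D$, since otherwise \eqref{growth} would bound the width of the lower top by $4\kappa\beta D<D$. So every step from the upper top to the lower is to a narrow child. The lower top then has width less than $D$, a contradiction.

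{\em Part 4.} Insert the cells in decreasing order of level, maintaining the components. Only $O(n)$ different sets of cells occur as branches, each on an interval of levels. For each component and each of the $O(L^2)$ functions that define the widths, keep the values at the ends of the leaving edges in a search tree, merging smaller trees into larger ones. This yields all widths and ranks in time $\Ot(n)$.

Width and rank are constant on each interval. So in a downward traversal we can find the next top in an interval, or learn that there is none, in constant time. By the proof of part 1, the tops that a given edge leaves are successive narrow children, so there are $O(L)$ of them. Hence there are $\Ot(n)$ tops in all. Finally, truncated shortest path searches produce the sets $\bar Y$, whose total size is $\Ot(n)$ by part 3.
\end{proof}

\end{document}
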